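# Tight Lower Bounds for Algebraic Degeneracy Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

The $k$-POL problem asks whether a fixed $k$-variate polynomial $F$ has a zero on the product of $k$ given lists of $n$ real numbers. For linear $F$, Kane, Lovett, and Moran solved it with $O(n\log^2 n)$ sign tests. For $F$ of degree $\delta$, treating every monomial as a new variable gives $O(n^\delta\log^2 n)$ tests.

We prove that this linearization is essentially optimal. For every $\delta\ge2$ and $\varepsilon>0$, and for almost every polynomial of degree $\delta$ in sufficiently many variables, $k$-POL requires algebraic decision trees of depth $\Omega(n^{\delta-\varepsilon})$. A sum of sufficiently many products of $\delta$ variables is an explicit example. The bound is unconditional, and holds for randomized trees whose tests have degree up to a small power of $n$.

For affine degeneracy testing in $\mathbb R^d$, we obtain a lower bound with exponent $2^{\Omega(\sqrt{\log d})}$ in the same model. For inputs in homogeneous coordinates, we also extend the $\Omega(n^d)$ bound of Erickson and Seidel from sidedness queries to all tests of degree $d+1$.

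# 1 Introduction

*Algebraic degeneracy testing* is the problem of detecting a zero of a fixed polynomial on a finite grid. It contains $k$-SUM, as well as general position testing for points that lie on prescribed polynomial curves.

▶ **Problem 1** ($k$-POL). *Fix $F\in\mathbb R[x_1,\dots,x_k]$. Given lists $A_1,\dots,A_k$ of $n$ real numbers each, decide whether $F(a)=0$ for some $a\in A_1\times\dots\times A_k$.*

Cardinal and Sharir [8] solved this problem in time $n^{k-2+O(1/k)}$ on the real RAM, and gave shallower algebraic decision trees for $k=4$ and $k=5$. They asked for lower bounds that exceed those for $k$-SUM, and for faster nonuniform algorithms for every $k$. We answer the first question in the algebraic decision tree model. We also determine the best nonuniform exponent, up to an arbitrarily small error, for almost all polynomials of a given degree in many variables.

An *algebraic decision tree* is a finite tree whose internal nodes branch on the signs of real polynomials in the input, called *tests*. A polynomial is *$\Delta$-local* if each of its monomials contains at most $\Delta$ distinct variables. A tree is $\Delta$-local if all its tests are. This covers tests of degree at most $\Delta$ in all the inputs, and tests of any degree in at most $\Delta$ inputs.

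A *randomized* tree is a finitely supported distribution on trees that is correct with probability at least $2/3$ on every input. Its depth is the largest expected number of tests on an input. All our lower bounds hold for randomized trees. Constants in asymptotic bounds in $n$ may depend on all other parameters.

## 1.1 Previous related work

Meyer auf der Heide [19] and Meiser [18] showed that linear degeneracy testing has decision trees of polynomial depth, with an exponent independent of $k$. Kane, Lovett, and Moran [17] reduced the depth to $O(n\log^2n)$, using tests on $2k$ inputs. Erickson [13] proved a lower bound of $\Omega(n^{\lceil k/2\rceil})$ for linear tests on $k$ inputs, and Ailon and Chazelle [2] treated slightly wider tests.

Nonuniform upper bounds for nonlinear $F$ are due to Barba et al. [5] for $k=3$, to Aronov, Ezra, and Sharir [4] for planar variants, and to Cardinal and Sharir [8]. For trees of arbitrary bounded degree, the best published lower bound we know of is $\Omega(n\log n)$, by the method of Ben-Or [7]. Counting connected components cannot give more, since the arrangement of the $n^k$ relevant hypersurfaces has only $2^{O(n\log n)}$ cells [22].

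*Affine degeneracy testing* asks whether $d+1$ of $n$ points in $\mathbb R^d$ lie on a hyperplane. It takes time $O(n^d)$ [12]. Erickson and Seidel [15] proved a matching bound for sidedness queries, and Erickson [14] simplified the proof and admitted certain further queries.

These problems were long regarded as hard because of the 3SUM hypothesis, which has now been refuted [3, 9]. Dutta, Polak, and Schmidt [11] deduced a truly subquadratic collinearity test for points with small integer coordinates. Our bounds use no hypothesis.

## 1.2 Our results

Every polynomial of degree $\delta$ has a $k$-POL tree of degree $\delta$ and depth $O(n^\delta\log^2n)$. This follows directly from [17] (see Section 3.1). We show that the exponent cannot be lowered.

▶ **Theorem 2.** *For every integer $\delta\ge2$ and every $0<\varepsilon<1$, there are $K$ and $c>0$ such that every $n^c$-local tree solving $k$-POL for*

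$$\sum_{j=1}^{K}x_{j,1}x_{j,2}\cdots x_{j,\delta}\qquad(k=K\delta)$$

*has depth $\Omega(n^{\delta-\varepsilon})$.*

Some polynomials are much easier. For instance, $k$-POL for $x_1^\delta+\dots+x_k^\delta$ reduces to $k$-SUM. Such polynomials are exceptional.

▶ **Theorem 3.** *Fix $\delta$ and $\varepsilon$ as above. There is $c>0$ with the following property. Let $F$ be a $k$-variate polynomial of degree $\delta$ with independent standard Gaussian coefficients. With probability tending to $1$ as $k\to\infty$, every $n^c$-local tree solving $k$-POL for $F$ has depth $\Omega(n^{\delta-\varepsilon})$.*

**Application to affine degeneracy testing.**

The construction also gives bounds in terms of $k$ or $d$ alone. Unlike in the linear case, the exponent must grow with these parameters.

▶ **Theorem 4.** *For every large $d$ there is $c>0$ such that every $n^c$-local tree for affine degeneracy testing in $\mathbb R^d$ has depth $\Omega(n^{f(d)})$, where $f(d)=2^{\Omega(\sqrt{\log d})}$. The same holds, with $k$ in place of $d$, for $k$-POL with a suitable polynomial.*

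When the tests have the degree of the orientation determinant, we get the exact exponent for inputs in homogeneous coordinates.

▶ **Theorem 5.** *Let $d\ge2$. Every tree of degree $d+1$ that decides whether $n$ vectors in $\mathbb R^{d+1}$ include $d+1$ linearly dependent ones has depth $\Omega(n^d)$.*

**Hidden crossings.**

As in [13, 15], we find one nondegenerate input that can be made degenerate in many ways, each test noticing only a few of them. Separating magnitudes reduces a test to a leading part, an idea also used in [16]. In our setting, that part sees only a small portion of the input.

The main work is to hide the deformations from every such partial view. We write the input as a recursive encoding of a tensor of order $\delta$. The encoding combines the masked multiplication of Beaver [6] with sparse hashing in the style of Siegel [20] and of Christiani, Pagh, and Thorup [10]. Similar recursions occur in functional encryption [1], and codes were used for linear decision trees in [2].

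**Organization of the paper.**

Section 2 contains the adversary construction. Theorems 2 and 3 are proved in Section 3, and Theorems 4 and 5 in Section 4.

# 2 Hidden crossings

An input to $k$-POL is a point of $\mathbb R^{kn}$. A *tuple* $e$ selects one position in each list, and $F_e$ denotes the polynomial on $\mathbb R^{kn}$ obtained by evaluating $F$ at these positions.

## 2.1 Statement

▶ **Theorem 6** (Hidden crossings). *Fix $\delta\ge2$ and $0<\varepsilon<1$. There are $c>0$ and a polynomial $F$ of degree $\delta$ in $k=(\delta/\varepsilon)^{O(\log\delta)}$ variables, given by a formula over $+,-,\times$ that uses each variable once, such that the following holds.*

*For every large $n$ there is a nonempty set $E$ of tuples such that, for every finite set $\mathcal P$ of nonzero polynomials on $\mathbb R^{kn}$, there are a point $x$ and closed segments $\sigma_e$, $e\in E$, starting at $x$, with these properties:*

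1. *No polynomial of $\mathcal P$ vanishes at $x$.*
2. *$F_e$ has strictly opposite signs at the two ends of $\sigma_e$.*
3. *Each $n^c$-local polynomial of $\mathcal P$ has a zero on at most an $O(n^{\varepsilon-\delta})$ fraction of the segments. The constant does not depend on $\mathcal P$.*

We use the theorem through the next corollary. Call an affine map *simple* if each output coordinate depends on at most one input coordinate.

▶ **Corollary 7.** *Let $F$, $c$ and $E$ be as in Theorem 6, and let $\mathcal D$ be a finite set of nonzero polynomials on $\mathbb R^N$. Suppose that there is a simple map $\iota:\mathbb R^{kn}\to\mathbb R^N$ such that every $F_e$, $e\in E$, equals $\pm\Phi\circ\iota$ for some $\Phi\in\mathcal D$. Then every $n^c$-local tree deciding whether some member of $\mathcal D$ vanishes has depth $\Omega(n^{\delta-\varepsilon})$.*

**Proof.** We may assume that no test is the zero polynomial. Let $P$ range over $\mathcal D$ and the tests of all trees in the distribution. Choose $g\in\mathbb R^N$ at which the top-degree homogeneous part of every $P$ is nonzero. Then $P(\iota(x)+\zeta g)$ is a nonzero polynomial in $(x,\zeta)$. Let $P^*(x)$ be the coefficient of its lowest power of $\zeta$. Since $\iota$ is simple, $P^*$ is $n^c$-local whenever $P$ is.

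Apply Theorem 6 to the polynomials $P^*$. By compactness, the following hold for a sufficiently small $\zeta>0$.

- The point $y=\iota(x)+\zeta g$ is a negative instance.
- Each segment $\iota(\sigma_e)+\zeta g$ contains a positive instance $y_e$, because some $\Phi\in\mathcal D$ changes sign along it.
- A test $P$ has constant sign on that segment whenever $P^*$ has no zero on $\sigma_e$.

For every $e$, the answers on $y$ and $y_e$ differ with probability at least $1/3$. When they differ, the path followed by $y$ contains a test $P$ such that $P^*$ has a zero on $\sigma_e$. Let $T$ be the expected length of this path. Averaging over $e$ gives $T\cdot O(n^{\varepsilon-\delta})\ge1/3$. ◀

## 2.2 Proof

The input will encode an $m\times\dots\times m$ tensor of order $\delta$ with slightly more than $m$ numbers. Each entry of the tensor will be the value of $F$ on one tuple. We start from an encoding of the zero tensor and deform it so that a single entry becomes nonzero. To any small view that does not contain all $\delta$ indices of that entry, the result will look exactly like a nearby encoding of zero.

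Write $[m]=\{1,\dots,m\}$. For a large integer $m$, put

$$\gamma=\varepsilon/\delta^2,\qquad w=\lceil8\delta/\gamma\rceil,\qquad q=\lceil m^\gamma\rceil,\qquad \Delta=\lfloor m^{\gamma/2}\rfloor .$$

**Sparse matrices.**

▶ **Lemma 8.** *There are functions $h_1,\dots,h_w:[m]\to[q]$ such that every nonempty $I\subseteq[m]$ of size at most $\Delta$ has an element $i$ for which $h_\ell(i)\in h_\ell(I\setminus\{i\})$ holds for fewer than $w/\delta$ values of $\ell$.*

**Proof.** Choose all values independently and uniformly. Fix $I$ of size $s$, and expose its $sw$ values one at a time. A value is a *repeat* if it equals an earlier value of the same function. Each value is a repeat with conditional probability at most $\Delta/q\le m^{-\gamma/2}$. Hence the probability of at least $sw/(2\delta)$ repeats is at most

$$2^{sw}m^{-\gamma sw/(4\delta)}\le2^{sw}m^{-2s}.$$

The sum over all $I$ is at most $\sum_{s\ge1}(2^w/m)^s<1$. So for some choice, every $I$ has fewer than $|I|w/(2\delta)$ repeats.

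The number of pairs $(i,\ell)$ with $i\in I$ and $h_\ell(i)\in h_\ell(I\setminus\{i\})$ is at most twice the number of repeats. Averaging over $i$ finishes the proof. ◀

We call the elements of $[\delta]$ *roles*. For a nonempty set $R$ of roles, let

$$J_R=[m]^R,\qquad S_R=[w]\times[q]^R .$$

An element $j\in J_R$ has $w$ *addresses* $\mathrm{ad}_\ell(j)=(\ell,(h_\ell(j_r))_{r\in R})\in S_R$. Let $G_R$ be the $J_R\times S_R$ matrix whose row $j$ has ones at these addresses and zeros elsewhere.

A *view* is a sequence of sets $I_1,\dots,I_\delta\subseteq[m]$, each of size at most $\Delta$. We write $I_R=\prod_{r\in R}I_r$.

▶ **Lemma 9.** *For every view, the rows of $G_R$ indexed by $I_R$ are linearly independent.*

**Proof.** Order each $I_r$ by repeatedly removing an element given by Lemma 8. Each element then collides with later elements under fewer than $w/\delta$ of the functions.

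Consider a nontrivial linear combination of the rows. Let $j$ be minimal in its support for the product order. Since $|R|\le\delta$, there is an $\ell$ under which no coordinate $j_r$ collides with a later element of $I_r$. Any row $j'\in I_R$ with a one in column $\mathrm{ad}_\ell(j)$ therefore satisfies $j'\le j$. Only $j$ contributes to this column, so the combination is nonzero. ◀

**The encoding.**

Fix a recursive splitting of $[\delta]$ into halves, of depth $\lceil\log_2\delta\rceil$. From now on, $R$ is one of the sets in this splitting. If $|R|>1$, its halves are $U$ and $V$, and we regard vectors in $\mathbb R^{J_R}$ as $J_U\times J_V$ matrices.

For $z\in\mathbb R^{S_R}$, define the $S_U\times S_V$ matrix $Z$ as follows. Its entry at $((\ell,\alpha),(\ell',\beta))$ is $z(\ell,\alpha,\beta)$ if $\ell=\ell'$, and is zero otherwise. Then

$$G_Rz=G_UZG_V^{\mathsf T}. \tag{1}$$

Let $\eta=(\eta_1,\dots,\eta_\delta)$ be vectors in $\mathbb R^m$, and define $\eta_R\in\mathbb R^{J_R}$ by $\eta_R(j)=\prod_{r\in R}\eta_r(j_r)$. A *message* on $R$ is a pair $(p,z)\in\mathbb R\times\mathbb R^{S_R}$. Its *value* is

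$$y=p\,\eta_R+G_Rz .$$

We encode a message as a collection of *tables*, which are vectors in $\mathbb R^m$, each assigned to a role. If $R=\{r\}$, the encoding is the single table $y$, of role $r$.

Otherwise we choose *keys* $s\in\mathbb R^{S_U}$, $t\in\mathbb R^{S_V}$ and $M\in\mathbb R^{S_U\times S_V}$, and set

$$\begin{aligned}a&=\eta_U+G_Us,& C&=p\,s\,\eta_V^{\mathsf T}+MG_V^{\mathsf T},\\ b&=p\,\eta_V+G_Vt,\qquad& D&=a\,t^{\mathsf T}-G_U(M+Z).\end{aligned} \tag{2}$$

We have $ab^{\mathsf T}=p\,\eta_U\eta_V^{\mathsf T}+p\,G_Us\,\eta_V^{\mathsf T}+a\,t^{\mathsf T}G_V^{\mathsf T}$. Together with (1), this gives

$$y=ab^{\mathsf T}-G_UC-DG_V^{\mathsf T}. \tag{3}$$

The vectors $a$ and $b$, the rows of $C$, and the columns of $D$ are themselves values of messages:

| Vector | Message | On |
|---|---|---|
| $a$ | $(1,\ s)$ | $U$ |
| $b$ | $(p,\ t)$ | $V$ |
| row $u$ of $C$ | $(ps_u,\ M_{u,\cdot})$ | $V$ |
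| column $v$ of $D$ | $(t_v,\ t_vs-M_{\cdot,v}-Z_{\cdot,v})$ | $U$ |

The encoding of $(p,z)$ consists of the encodings of all these *child messages*, each made with its own keys. Let $\rho$ be the vector of all keys used in the recursion.

Three facts follow by induction.

- There are $O(q^{|R|-1})$ tables, since there are $O(q^{|V|})$ children on $U$ and $O(q^{|U|})$ children on $V$.
- The tables are polynomial in $\rho$ and affine in $\eta$, since the messages do not involve $\eta$.
- For $\eta=0$ the tables do not depend on $p$, since the second components of the child messages do not involve $p$.

**The polynomial.**

We define polynomials $F_R$ whose variables are assigned to roles. For $R=\{r\}$, let $F_R$ be a single *table variable* of role $r$. Otherwise let

$$F_R=F_U^{(0)}F_V^{(0)}-\Lambda_U\sum_{\ell=1}^wF_V^{(\ell)}-\Lambda_V\sum_{\ell=1}^wF_U^{(\ell)} . \tag{4}$$

The superscripts denote copies on disjoint sets of variables. The factor $\Lambda_U$ is a product of new *unit variables*, one for each role in $U$, and similarly for $\Lambda_V$.

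Set $F=F_{[\delta]}$. The formula uses each variable once, and each monomial of $F$ contains exactly one variable of each role. The number $k_R$ of variables of $F_R$ satisfies

$$k_R=(w+1)(k_U+k_V)+|R|\le(w+2)(k_U+k_V).$$

Hence $k\le(2w+4)^{\lceil\log_2\delta\rceil}=(\delta/\varepsilon)^{O(\log\delta)}$.

▷ **Claim 10** (Decoding). For each $j\in J_R$, one can assign to each table variable of $F_R$ a table of the same role, depending only on $j$, with the following property. Give each table variable of role $r$ the $j_r$-th entry of its table, and set all unit variables to $1$. Then $F_R$ evaluates to $y(j)$.

**Proof.** This is clear for $|R|=1$. Otherwise write $j=(j_U,j_V)$. By (3),

$$y(j)=a(j_U)\,b(j_V)-\sum_{\ell=1}^wC(\mathrm{ad}_\ell(j_U),j_V)-\sum_{\ell=1}^wD(j_U,\mathrm{ad}_\ell(j_V)).$$

Compare with (4), and apply induction to the $2w+2$ child messages that occur here. ◀

The next claim is the heart of the proof. Two encodings *agree on a view* if, for each role $r$, their corresponding tables of role $r$ have the same entries at all positions in $I_r$.

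▷ **Claim 11** (Hiding). Fix a view, a message $(p,z)$ on $R$, and keys $\rho$. Let $\eta(\tau)$ and $\tilde z(\tau)$ be polynomial in a real parameter $\tau$, with $\eta(0)=0$ and $\tilde z(0)=z$. Suppose that for all $\tau$,

$$p\,\eta_R(\tau)+G_Rz=G_R\tilde z(\tau)\quad\text{on }I_R. \tag{5}$$

Then there are keys $\tilde\rho(\tau)$, polynomial in $\tau$ and with $\tilde\rho(0)=\rho$, such that the following two encodings agree on the view for all $\tau$:

- the encoding of $(p,z)$ with vectors $\eta(\tau)$ and keys $\rho$;
- the encoding of $(p,\tilde z(\tau))$ with vectors $0$ and keys $\tilde\rho(\tau)$.

**Proof.** For $|R|=1$ this is (5). Let $|R|>1$. A hat denotes restriction to the rows in $I_U$ or $I_V$, and we omit $\tau$ from the notation. By Lemma 9, $\hat G_U$ and $\hat G_V$ have right inverses $H_U$ and $H_V$. If an index set is empty, the corresponding matrices are empty and the computations below remain valid.

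We first choose the keys at $R$. Put

$$\tilde s=s+H_U\hat\eta_U,\qquad \tilde t=t+p\,H_V\hat\eta_V,\qquad \tilde M=M+W,$$

with $W$ to be determined. For the second encoding, (2) becomes

$$\tilde a=G_U\tilde s,\qquad \tilde b=G_V\tilde t,\qquad \tilde C=\tilde MG_V^{\mathsf T},\qquad \tilde D=\tilde a\,\tilde t^{\,\mathsf T}-G_U(\tilde M+\tilde Z).$$

Thus $\tilde a=a$ on $I_U$ and $\tilde b=b$ on $I_V$. We also want $\tilde C=C$ on the columns in $I_V$, and $\tilde D=D$ on the rows in $I_U$. These two requirements are

$$W\hat G_V^{\mathsf T}=X,\qquad \hat G_UW=Y, \tag{6}$$

where

$$X=p\,s\,\hat\eta_V^{\mathsf T},\qquad Y=\hat a\,(\tilde t-t)^{\mathsf T}-\hat G_U(\tilde Z-Z).$$

By (1) and (5), $\hat G_U(\tilde Z-Z)\hat G_V^{\mathsf T}=p\,\hat\eta_U\hat\eta_V^{\mathsf T}$. Therefore

$$Y\hat G_V^{\mathsf T}=p\,(\hat a-\hat\eta_U)\,\hat\eta_V^{\mathsf T}=\hat G_UX .$$

With this identity, direct substitution shows that

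$$W=XH_V^{\mathsf T}+H_UY-H_U\hat G_UXH_V^{\mathsf T}$$

solves (6). The keys $\tilde s,\tilde t,\tilde M$ are polynomial in $\tau$, and equal $s,t,M$ at $\tau=0$.

Corresponding child messages of the two encodings now have the same values on $I_U$ or $I_V$, as appropriate. Their second components coincide at $\tau=0$, and are polynomial in $\tau$. In the second encoding, the first components are irrelevant. Each pair of children thus satisfies the hypothesis of the claim. Different children have separate keys, so induction supplies the rest of $\tilde\rho(\tau)$. ◀

**Proof of Theorem 6.** Encode the message $(p,0)$ on $[\delta]$, where $p=\pm1$, and form one list for each variable of $F$. Every position receives an *owner* in $[\delta]\times[m]$.

- For a table variable of role $r$, the list contains all entries of all tables of role $r$. The $i$-th entry of a table has owner $(r,i)$.
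- For a unit variable of role $r$, the list contains $m$ ones, with owners $(r,1),\dots,(r,m)$.

The lists have length $O(mq^{\delta-1})$. Choose $m=\Theta(n^{1/(1+\gamma(\delta-1))})$ so that their lengths are at most $n$. Pad them to length $n$ with zeros, whose owners are arbitrary.

For each $e\in[m]^\delta$, Claim 10 specifies a tuple, which we also call $e$. Its positions of role $r$ have owner $(r,e_r)$. Let $E$ be the set of these $m^\delta$ tuples.

Let $x_0(\rho)\in\mathbb R^{kn}$ be the input obtained from $\eta=0$. Let $x_{e,p}(\tau)$ be the input obtained, with the same keys, when each $\eta_r$ is $\tau$ times the $e_r$-th unit vector. This input is affine in $\tau$, and

$$x_{e,p}(0)=x_0(\rho),\qquad F_e(x_{e,p}(\tau))=p\,\tau^\delta. \tag{7}$$

Now let $\mathcal P$ be given. We may assume that it contains every $F_e$.

*Leading parts.* The *profile* of a monomial records, for each owner, its total degree in the coordinates with that owner. Give each owner $o$ a positive integer weight $\omega_o$, so that distinct profiles occurring in $\mathcal P$ have distinct weighted sums. For $P\in\mathcal P$, let $P^\sharp$ be the sum of its terms of largest weight. These terms share one profile. Note that $F_e^\sharp=F_e$.

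If $P$ is $\Delta$-local, this profile involves at most $\Delta$ owners. Define the view of $P$ by letting $I_r$ consist of those $i$ for which $(r,i)$ is one of these owners. We say that $P$ *covers* $e$ if $e\in I_1\times\dots\times I_\delta$. It covers at most $\Delta^\delta$ tuples.

*Choice of keys.* Choose $g\in\mathbb R^{kn}$ such that $P^\sharp(g)\neq0$ for all $P\in\mathcal P$. Since $P^\sharp$ is homogeneous, $P^\sharp(x_0(\rho)+\theta g)$ is a nonzero polynomial in $(\rho,\theta)$. Write it as

$$P^\sharp(x_0(\rho)+\theta g)=\theta^{\nu_P}\bigl(Q_P(\rho)+\theta\,Q'_P(\rho,\theta)\bigr),\qquad Q_P\not\equiv0. \tag{8}$$

Fix $\rho$ such that $Q_P(\rho)\ne0$ for all $P\in\mathcal P$.

Suppose that $P$ is $\Delta$-local and does not cover $e$. The tensor $\eta_{[\delta]}(\tau)$ used in $x_{e,p}(\tau)$ is supported at $e$, so it vanishes on $I_{[\delta]}$. Claim 11, with $z=\tilde z=0$, gives keys $\tilde\rho(\tau)$, depending on $P$, $e$ and $p$, such that $\tilde\rho(0)=\rho$ and

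$$P^\sharp(x_{e,p}(\tau)+\theta g)=P^\sharp(x_0(\tilde\rho(\tau))+\theta g)\quad\text{for all }\tau,\theta. \tag{9}$$

There are finitely many such triples $(P,e,p)$. Fix $\tau_0>0$ such that, for all of them, $Q_P(\tilde\rho(\tau))\ne0$ on $[0,\tau_0]$.

*Perturbation.* Next choose $\theta>0$ sufficiently small, and put $x'=x_0(\rho)+\theta g$. By (7), (8), (9) and compactness, the following hold.

- No $P^\sharp$ vanishes at $x'$. In particular, no $F_e$ does.
- $F_e(x_{e,p}(\tau_0)+\theta g)$ has the sign of $p$, for all $e$ and both values of $p$.
- If $P$ is $\Delta$-local and does not cover $e$, then $P^\sharp(x_{e,p}(\tau)+\theta g)\ne0$ for $0\le\tau\le\tau_0$.

For each $e$, take $p=-\operatorname{sign}F_e(x')$ and let $\sigma'_e=\{x_{e,p}(\tau)+\theta g:0\le\tau\le\tau_0\}$.

*Scaling.* Let $T_L$ multiply each coordinate with owner $o$ by $L^{\omega_o}$. As $L\to\infty$, the polynomial $P\circ T_L$, divided by a suitable power of $L$, tends to $P^\sharp$ uniformly on compact sets. Also, $F_e\circ T_L$ is a positive multiple of $F_e$.

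For large $L$, the point $x=T_Lx'$ and the segments $\sigma_e=T_L\sigma'_e$ therefore satisfy properties 1 and 2. Moreover, a $\Delta$-local $P\in\mathcal P$ can vanish on $\sigma_e$ only if it covers $e$. The fraction of such $e$ is at most

$$(\Delta/m)^\delta\le m^{-\delta(1-\gamma/2)}=O(n^{\varepsilon-\delta}),$$

because

$$\frac{\delta(1-\gamma/2)}{1+\gamma(\delta-1)}\ge\delta(1-\gamma\delta)=\delta-\varepsilon .$$

Finally, $m\ge\sqrt n$ for large $n$, so $\Delta\ge n^{\gamma/5}$. Property 3 holds with $c=\gamma/5$. ◀

# 3 The decision tree complexity of $k$-POL

We first recall the upper bound, and then match it.

## 3.1 Linearization

▶ **Lemma 12** (Kane, Lovett, and Moran [17]). *For every $H\subseteq\{-1,0,1\}^N$ with $N,|H|\ge2$, the signs of $\langle h,z\rangle$ for all $h\in H$ can be determined, for any $z\in\mathbb R^N$, by a decision tree of depth $O(N\log N\log|H|)$. Its tests have the form $\langle h,z\rangle$ or $\langle h-h',z\rangle$, with $h,h'\in H$.*

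Let $F$ be any polynomial of degree $\delta$. Introduce one coordinate of $z$ for each term of $F$ and each choice of list positions for the variables of that term. This coordinate is the value of the term, including its coefficient.

There are $N=O(n^\delta)$ coordinates, and each of the $n^k$ values $F(a)$ is a sum of some of them. Lemma 12 yields a tree of depth $O(n^\delta\log^2n)$ whose tests are $F(a)$ and $F(a)-F(a')$.

## 3.2 Matching lower bounds

Let $F(x_1,\dots,x_k)$ be the polynomial of Theorem 6. A polynomial $F'(y)$ *represents* $F$ if some substitution

$$y_l=\alpha_l+\beta_l\,x_{\xi(l)}\qquad(\alpha_l,\beta_l\in\mathbb R,\ \ \xi(l)\in[k])$$

turns $F'$ into $F$. In that case, form the $l$-th list for $F'$ by applying $x\mapsto\alpha_l+\beta_lx$ to the list $A_{\xi(l)}$. This defines a simple map, under which every $F_e$ is the value of $F'$ on a tuple. By Corollary 7, the lower bound $\Omega(n^{\delta-\varepsilon})$ holds for $F'$.

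**Proof of Theorem 2.** Let $K$ be the number of monomials of $F$. Each of them is a product of $\delta$ variables. Substitute the variables of the $j$-th monomial for $x_{j,1},\dots,x_{j,\delta}$, and absorb its coefficient into $x_{j,1}$. This shows that the sum of products represents $F$. ◀

**Proof of Theorem 3.** We exhibit an open set of polynomials that represent $F$. For each monomial $\mu$ in $x_1,\dots,x_k$ of degree between $1$ and $\delta$, write $\mu=x_{\xi(\mu)}\,\mu'$. Using variables $y_0,y_1,\dots,y_k$ and one further variable $y_\mu$ for each $\mu$, define

$$F^\circ=F(y_1,\dots,y_k)+y_0+\sum_\mu y_\mu\,\mu'(y_1,\dots,y_k).$$

This polynomial has degree $\delta$ and no constant term. Let $k_1$ be its number of variables. Put $\xi(l)=l$ for $1\le l\le k$, and $\xi(0)=1$.

Fix $\kappa\in\mathbb R$. Take $\beta_1=\dots=\beta_k=1$ and $\alpha_0=-\kappa$, and set all other parameters to zero. This substitution turns $F^\circ+\kappa$ into $F$. At these parameters, the derivative of the substituted polynomial with respect to $\beta_\mu$ is $\mu$, and its derivative with respect to $\alpha_0$ is $1$. These derivatives span all polynomials of degree at most $\delta$ in $x$. By the implicit function theorem, every $k_1$-variate polynomial of degree at most $\delta$ that is close enough to $F^\circ+\kappa$ represents $F$.

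Now let $F'$ be a Gaussian polynomial of degree $\delta$ in $k'$ variables, and condition on its constant term $\kappa$. Choose $\lfloor k'/k_1\rfloor$ disjoint groups of $k_1$ variables. Restrict $F'$ to each group by setting all other variables to zero. The restrictions are conditionally independent, and each represents $F$ with the same probability $\pi(\kappa)>0$. If one of them does, then so does $F'$.

The probability that $F'$ fails to represent $F$ is thus at most

$$\mathbb E_\kappa\,(1-\pi(\kappa))^{\lfloor k'/k_1\rfloor}.$$

By dominated convergence, this tends to zero as $k'\to\infty$. ◀

# 4 Lower bounds for affine degeneracy testing

## 4.1 Tests of arbitrary degree

**Proof of Theorem 4.** Apply Theorem 6 with $\varepsilon=1/2$. The polynomial $F$ has $k=2^{O(\log^2\delta)}$ variables. Corollary 7, with $\iota$ the identity, gives the exponent $\delta-1/2$. Adding unused variables preserves this bound. Taking $\delta$ as large as the number of variables allows proves the statement about $k$-POL.

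For the geometric statement we write $F$ as a determinant, following Valiant [21]. Convert its formula into a directed acyclic graph with $O(k)$ vertices, using series composition for products and parallel composition for sums. The edges carry variables or constants $\pm1$, and $F$ is the sum, over all source-to-sink paths, of the product of the labels. Each variable labels one edge. After subdividing edges, we may assume that this edge is the only one leaving its tail.

Let $B$ be the weighted adjacency matrix. It is nilpotent, so $\det(\mathrm{Id}-B)=1$, and $F$ is the source-to-sink entry of $(\mathrm{Id}-B)^{-1}$. By Cramer's rule, $F=\pm\det B'$ for a square submatrix $B'$ of $\mathrm{Id}-B$. Each row of $B'$ is an affine function of at most one variable, and each variable occurs in one row. By appending an identity block, we can make $B'$ a $d\times d$ matrix for any $d\ge d_0$, where $d_0=2^{O(\log^2\delta)}$.

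Given the $k$ lists, take the following points in $\mathbb R^d$:

- the origin and the constant rows of $B'$;
- for each variable and each entry of its list, the row containing that variable, evaluated at that entry.

This is a simple map to configurations of at most $kn+d+1$ points. Further fixed points can be added to reach a prescribed size. Up to sign, $F_e$ is the orientation determinant of the origin and $d$ of the other points.

Apply Corollary 7, with $\mathcal D$ the set of all orientation determinants. It gives the exponent $\delta-1/2$, after halving $c$ to account for the change in input size. We can take $\delta=2^{\Omega(\sqrt{\log d})}$. ◀

## 4.2 Tests of degree $d+1$

Here we combine the scaling step of Section 2 with the curve and the generic change of coordinates used by Erickson [14].

**Proof of Theorem 5.** Put $k=d+1$ and $v(t)=(1,t,\dots,t^{k-2},t^k)$. Then

$$\det(v(t_1),\dots,v(t_k))=\Bigl(\sum_it_i\Bigr)\prod_{i<j}(t_j-t_i). \tag{10}$$

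Any $k-1$ of these vectors with distinct parameters are linearly independent.

Let $t_1,\dots,t_n$ be consecutive integers centered at zero, and let $E$ be the family of $k$-subsets of indices whose parameters sum to zero. Choosing $k-1$ distinct positive integers below $n/(3k)$, together with the negative of their sum, shows that $|E|=\Omega(n^{k-1})$.

Give the $n$ input vectors distinct owners, and define the leading part $P^\sharp$ of each nonzero test $P$ as in Section 2. It is homogeneous in each vector separately. Since $\deg P\le k$, it depends only on the vectors in some $k$-subset $e_P$.

If $e_P\notin E$, let $Q_P=P^\sharp$. If $e_P\in E$, let $Q_P$ be the quotient of $P^\sharp$ by the largest power of $\det_{e_P}$ that divides it, where $\det_{e_P}$ is the determinant of the vectors in $e_P$.

We claim that $Q_P$, evaluated at the vectors $g\,v(t_i)$ for $i\in e_P$, is a nonzero polynomial in the $k\times k$ matrix $g$.

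- If $e_P\notin E$, the vectors $v(t_i)$ form a basis, so their images are arbitrary.
- If $e_P\in E$, they satisfy a single linear relation, whose coefficients are all nonzero. Their images range over all $k$-tuples satisfying this relation. Suppose that $Q_P$ vanishes on all of them. By separate homogeneity, it vanishes on every $k$-tuple that satisfies some relation with all coefficients nonzero. By continuity, it vanishes on all real singular matrices. These are Zariski dense in the zero set of the irreducible polynomial $\det_{e_P}$. Hence $\det_{e_P}$ divides $Q_P$, a contradiction.

Fix an invertible $g$ for which all these values are nonzero. For a small $\theta>0$, start from the vectors $g\,v(t_i+\theta)$. By (10), they form a negative instance.

For $e\in E$, continuously decrease the parameters indexed by $e$ from $t_i+\theta$ to $t_i$. This path ends at a positive instance. Along the path, every other set in $E$ has parameter sum at least $\theta$, so its determinant stays nonzero. If $\theta$ is small enough, every $Q_P$ also stays nonzero. Hence $P^\sharp$ has no zero on the path unless $e=e_P$.

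Apply the scaling $T_L$ with $L$ large. It preserves linear dependence and independence. Each test $P$ now has constant sign on every path, except possibly the one indexed by $e_P$. The averaging argument of Corollary 7 gives depth at least $|E|/3=\Omega(n^d)$. ◀

# Conclusion

Our bounds concern decision trees. They do not apply to algebraic computation trees or to the unrestricted real RAM, which can undo the scaling by division and then solve large linear systems.

Theorems 2 and 3 need many variables, and say nothing about 3-POL or collinearity testing. As a function of $k$ alone, the worst-case exponent of $k$-POL lies between $2^{\Omega(\sqrt{\log k})}$ and $k$, and we do not know whether it grows linearly. It also remains open whether Theorem 5 holds for tests of every constant degree.
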